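\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\DTIME}{\mathrm{DTIME}}
\newcommand{\NTIME}{\mathrm{NTIME}}

\title{Long Paths in Graphs that Have Few Pages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in a book embedding with a bounded number of pages, one can delete an $\varepsilon$ fraction of the edges so that all paths running from left to right have bounded length. This improves the segregator theorem of Paul, Pippenger, Szemer\'edi and Trotter from $\log^* n$ to a power of $\log\log n$, and we show that the double logarithm cannot be avoided. It follows that nondeterministic linear time is not contained in deterministic time $n(\log\log n)^{o(1)}$ on multitape Turing machines.
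\end{abstract}

\section{Introduction}

In a {\em book embedding}, the nodes of a graph are arranged along a line, the {\em spine}, and the edges are distributed among half-planes, the {\em pages}, so that no two edges of a page cross \cite{BK}. A page behaves like a stack: when the spine is read from left to right, the edge that was opened last is closed first. A Turing machine tape amounts to two stacks. Hence the graph that records the flow of information in a multitape computation comes with an embedding in a bounded number of pages, with time as the spine. Structural theorems about book embeddings are therefore also theorems about computation.

Yannakakis proved that four pages suffice for planar graphs \cite{Ya1} and that four can be necessary \cite{Ya2}; the lower bound was also obtained in \cite{B+}. A basic question in this area is the converse one: what structure does a small number of pages force? Two pages force planarity, and thus small separators. Whether $k$ pages force sublinear separators was studied in the 1980s because of its consequences for Turing machines \cite{GKS}. The answer is no, since there are expanders with three pages \cite{BY,DSW}.

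For computation, however, the relevant paths are those that follow the direction of time. Direct every edge from left to right, and suppose that the number of pages and the in-degrees are bounded. Paul, Pippenger, Szemer\'edi and Trotter \cite{PPST} proved in 1983 that one can delete $O(n/\log^* n)$ of the $n$ nodes so that every remaining node can be reached from only $O(n/\log^* n)$ others. They called such a set a {\em segregator}. They used it to speed up deterministic machines by a factor $\log^* t$ with four alternating quantifiers, and deduced that $\NTIME(n)\neq\DTIME(n)$. Gupta \cite{Gu} reduced the number of quantifiers to two, and Santhanam \cite{Sa} extended the separation to time $n\sqrt{\log^* n}$. To our knowledge, the factor $\log^* n$ on which these results rest has not been improved. Larger savings are known with an unbounded number of alternations \cite{DT} and for space \cite{HPV,Wi}, but they are not known to give such separations.

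We prove a much stronger structural theorem. From any graph embedded in $k$ pages one can delete an $\varepsilon$ fraction of the edges so that the length of every remaining left-to-right path is bounded by a function of $k$ and $\varepsilon$ alone (Theorem \ref{thm:depth}). Valiant \cite{Va} gave a theorem of this kind for series-parallel graphs, which covers the case of one page (see \cite{Ca}). For general acyclic graphs it is false, even if the degrees are bounded \cite{Sc}.

As a consequence, segregators of size $O(n/(\log\log n)^{1/(3k)})$ exist, and they leave each node reachable from only $n^{o(1)}$ others (Corollary \ref{cor:seg}). For a suitable constant $k$, we construct graphs for which no bound better than $n/\log\log n$ is possible (Theorem \ref{thm:lower}). Thus the correct factor in the segregator problem lies between two powers of $\log\log n$. We do not determine the best exponent.

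For Turing machines, we obtain a speedup of $k$-tape machines by a factor $(\log\log t)^{1/(6k)}$ with two quantifiers (Theorem \ref{thm:speed}), and the separation
\[
\NTIME(n)\not\subseteq\DTIME\bigl(n\,(\log\log n)^{o(1)}\bigr)
\]
(Theorem \ref{thm:sep}). We show also that every linear-time computation can be written as a disjunction of $2^{\varepsilon n}$ CNF formulas of constant width (Theorem \ref{thm:cnf}).

A few words about the approach may be useful. The presence of expanders means that we cannot hope to break the graph into small pieces. Instead we group the edges into bundles, where all edges of a bundle pass over or touch a common node of the spine. A bundle may be large and may form an expander, but a left-to-right path can use at most two of its edges. The key step is to choose the bundles so that the graph describing which bundles meet has treewidth at most $3k$. As in \cite{Ya2}, the argument rests on controlling the edges that exit an interval of the spine. Graphs of bounded treewidth are easy to handle, and we delete whole bundles to destroy all long paths.

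Several ingredients come from earlier work. Splitting the spine recursively while limiting what exits each interval is the idea behind the colorings of circle graphs by Davies and McCarty \cite{DM} and Davies \cite{Da}. The step for bounded treewidth is essentially a theorem of Dvo\v{r}\'ak and Sereni \cite{DS}; we include a proof. The passage from graphs to machines follows the scheme of \cite{HPV,PPST,Gu}, and the passage to formulas follows \cite{Va}.

Section 2 fixes the terminology. Section 3 constructs the bundles and proves the structural theorem. Section 4 applies it to Turing machines, and Section 5 constructs the graphs for the lower bound.

\section{Preliminaries}

All graphs in this paper come with an ordering of their nodes, which we identify with $1,\ldots,n$. An edge $(u,v)$ has $u<v$ and is directed from its {\em tail} $u$ to $v$. Two edges $(u,v)$, $(u',v')$ {\em conflict} if $u<u'<v<v'$ or $u'<u<v'<v$. If we close the spine into a circle, this says that the four endpoints are distinct and alternate. A {\em $k$-page graph} is a graph whose edges are colored with $k$ colors so that edges of the same color do not conflict.

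Paths in such a graph are directed. The {\em depth} of the graph is the largest number of edges in a path. A node $u\ne v$ is a {\em predecessor} of $v$ if there is a path from $u$ to $v$. An {\em interval} is a set of consecutive nodes. Logarithms have base 2.

The upper bounds use only the following property of the pages.

\begin{proposition}\label{prop:exit}
Let an interval $I$ of a $k$-page graph be split into a left part $S_1$ and a right part $S_2$. Let $O_1,\ldots,O_m$ be pairwise disjoint intervals outside $I$. For each color, there is at most one $j$ such that both $S_1$ and $S_2$ are joined to $O_j$ by edges of that color.
\end{proposition}
\begin{proof}
Suppose that there are two such intervals. Name them $O,O'$ so that $S_1,S_2,O,O'$ appear in this order around the circle. An edge between $S_1$ and $O$ conflicts with every edge between $S_2$ and $O'$, a contradiction.
\end{proof}

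\section{The Tree}

Fix a $k$-page graph $G$. We arrange its nodes in a binary search tree. That is, we choose a node of the interval $\{1,\ldots,n\}$ as the root, and proceed recursively in the intervals to its left and to its right. Let $I_x$ be the interval consisting of $x$ and its descendants. The words {\em ancestor} and {\em descendant} always refer to this tree, and a node is not its own ancestor.

The {\em owner} of an edge $(u,v)$ is the highest node of the tree among $u,u+1,\ldots,v$. Equivalently, it is the unique node $x$ such that $u,v\in I_x$ and $u\le x\le v$. The edges with a common owner form a bundle. Define
\[
A(x)=\{\,y:\ y \text{ is an ancestor of } x \text{ and owns an edge with an endpoint in } I_x\,\}.
\]

\begin{lemma}\label{lem:tree}
The tree can be chosen so that $|A(x)|\le 3k$ for every node $x$.
\end{lemma}
\begin{proof}
We build the tree from the top. When we come to an interval $I$, the nodes above it have been chosen, and we know which edges they own. For $S\subseteq I$, let $\lambda_I(S)$ be the number of pairs $(y,c)$ such that $y$ is a node above $I$ and $y$ owns an edge of color $c$ with an endpoint in $S$. We maintain the condition $\lambda_I(I)\le 3k$, which implies the lemma. For the first interval we have $\lambda_I(I)=0$.

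Let $y$ be a node above $I$. Let $O_y$ be the interval obtained from $I_y$ by removing the subtree of the child of $y$ that contains $I$. If $y$ owns an edge with one endpoint in $I$, then the other endpoint is in $O_y$. The intervals $O_y$ are pairwise disjoint and lie outside $I$. Suppose that $I$ is split into a left part $S_1$ and a right part $S_2$. By Proposition \ref{prop:exit}, at most $k$ pairs $(y,c)$ are counted for both parts. Hence
\begin{equation}\label{eq:split}
\lambda_I(S_1)+\lambda_I(S_2)\le\lambda_I(I)+k\le 4k .
\end{equation}

Choose as the root of $I$ the first node $x$ for which $\lambda_I(\{u\in I:u\le x\})>2k$. If there is none, choose the last node of $I$. Let $I'$ and $I''$ be the parts of $I$ strictly to the left and to the right of $x$. We have $\lambda_I(I')\le 2k$ by the choice of $x$. Also $\lambda_I(I'')\le 2k$, either by (\ref{eq:split}) or because $I''$ is empty. The only new node above these two intervals is $x$, and it contributes at most $k$ pairs to each. Therefore $\lambda_{I'}(I')\le 3k$ and $\lambda_{I''}(I'')\le 3k$.
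\end{proof}

Fix such a tree. Let $Q$ be the undirected graph on the nodes of $G$ in which $x$ and $y$ are adjacent if $y\in A(x)$ or $x\in A(y)$. If $y,z\in A(x)$ and $y$ is the higher of the two, then $y\in A(z)$, because $I_x\subseteq I_z$. Thus the sets $A(x)$ have the following property.
\begin{quote}
$(*)$\quad For any two distinct members $y,z$ of $A(x)$, either $y\in A(z)$ or $z\in A(y)$.
\end{quote}
In particular $A(x)\cup\{x\}$ is a clique of $Q$. These cliques form a tree decomposition of width at most $3k$, although we will only use $(*)$.

\begin{lemma}\label{lem:owners}
Consider a path of $G$. Each node owns at most two of its edges, and if it owns two then they are consecutive. The distinct owners, in the order in which they occur, form a simple path of $Q$.
\end{lemma}
\begin{proof}
An edge $(u,v)$ owned by $x$ satisfies $u\le x\le v$. Since the path is increasing, two of its edges satisfy this condition only if one ends at $x$ and the other starts at $x$. If two consecutive edges meet at a node $z$, then both owners belong to the clique $A(z)\cup\{z\}$, so they are equal or adjacent.
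\end{proof}

It remains to destroy the long paths of $Q$. We do this by layering $Q$ repeatedly, as in \cite{DS}.

\begin{lemma}\label{lem:levels}
Suppose that every node $x$ is given a set $A(x)$ of at most $w$ of its ancestors, and that $(*)$ holds. Then one can assign vectors $\ell(x)\in\mathbb Z^w$ to the nodes with the following property. Whenever $y\in A(x)$, we have $\ell(x)\neq\ell(y)$, and $\ell_i(x)=\ell_i(y)+1$ in the first coordinate $i$ where the two vectors differ.
\end{lemma}
\begin{proof}
We use induction on $w$; the case $w=0$ is trivial. Define the first coordinate from the top of the tree down. Let $\ell_1(x)=0$ if $A(x)$ is empty, and otherwise let $\ell_1(x)=1+\min_{z\in A(x)}\ell_1(z)$. We claim that
\[
\ell_1(y)\le\ell_1(x)\le\ell_1(y)+1\qquad\text{for all } y\in A(x).
\]
The second inequality holds by definition. For the first, we use induction on the distance of $x$ from the root. Let $z\in A(x)$ attain the minimum. If $y=z$ we are done. If $z\in A(y)$, then $\ell_1(y)\le\ell_1(z)+1=\ell_1(x)$. If $y\in A(z)$, then $\ell_1(y)\le\ell_1(z)<\ell_1(x)$ by induction. By $(*)$ there are no other cases.

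Now let $A'(x)=\{y\in A(x):\ell_1(y)=\ell_1(x)\}$. If $A(x)$ is not empty, then the node attaining the minimum is missing from $A'(x)$. So $|A'(x)|\le w-1$. The sets $A'(x)$ satisfy $(*)$, because all members of $A'(x)$ have the same first coordinate. Applying the induction hypothesis to these sets gives the other $w-1$ coordinates.
\end{proof}

\begin{lemma}\label{lem:labels}
Let $R$ be a set of nodes with labels from a linearly ordered set of size $T$. Suppose that $y$ has a smaller label than $x$ whenever $x,y\in R$ and $y\in A(x)$. Then every simple path of $Q$ within $R$ has at most $2^T-1$ nodes.
\end{lemma}
\begin{proof}
We claim that on such a path the smallest label occurs only once. Otherwise, there is a path within $R$ whose two ends have the same label and whose inner nodes have larger labels. Take a shortest path of this kind. Adjacent nodes of $R$ have different labels, so the path has an inner node. Let $z$ be an inner node with the largest label. Its two neighbors on the path have smaller labels, so they belong to $A(z)$. By $(*)$ they are adjacent, and we can shorten the path by skipping $z$, a contradiction.

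Removing the node with the smallest label leaves at most two paths, each of which uses fewer labels. The bound follows by induction on the number of labels.
\end{proof}

We can now prove the structural theorem.

\begin{theorem}\label{thm:depth}
Let $G$ be a $k$-page graph with edge set $E$, and let $q\ge2$ be an integer. There is a set $F$ of at most $3k|E|/q$ edges such that $G-F$ has depth less than $2^{q^{3k}}$.
\end{theorem}
\begin{proof}
Take the tree of Lemma \ref{lem:tree} and the vectors of Lemma \ref{lem:levels}, with $w=3k$. For $\sigma\in\{0,\ldots,q-1\}$, say that $\sigma$ {\em discards} a node $x$ if some coordinate of $\ell(x)$ is congruent to $\sigma$ modulo $q$. Every node is discarded by at most $w$ values of $\sigma$. Hence for some $\sigma$ the discarded nodes own at most $w|E|/q$ edges. Let $F$ be the set of these edges, and let $R$ be the set of nodes that are not discarded.

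Label each $x\in R$ with the vector whose coordinates are $(\ell_i(x)-\sigma)\bmod q$. The labels lie in $\{1,\ldots,q-1\}^w$, which we order lexicographically. Suppose that $x,y\in R$ and $y\in A(x)$. In the first coordinate where $\ell(x)$ and $\ell(y)$ differ, the label of $x$ exceeds that of $y$ by one, since neither residue is zero. So Lemma \ref{lem:labels} applies with $T=(q-1)^w$.

The edges of a path of $G-F$ have their owners in $R$. By Lemma \ref{lem:owners}, the path has at most $2(2^T-1)<2^{q^w}$ edges.
\end{proof}

\begin{corollary}\label{cor:seg}
Fix $k\ge1$ and $d\ge2$. Every $k$-page graph with $n$ nodes and in-degrees at most $d$ has a set $F$ of $O(n/(\log\log n)^{1/(3k)})$ edges such that every node has at most $d^{\sqrt{\log n}+1}$ predecessors in $G-F$. The tails of these edges form a segregator with the same bounds.
\end{corollary}
\begin{proof}
We may assume that $n$ is large. Apply Theorem \ref{thm:depth} with $q=\lfloor(\frac12\log\log n)^{1/(3k)}\rfloor$. There are at most $dn$ edges, and the remaining depth is less than $\sqrt{\log n}$.
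\end{proof}

\section{The Machines}

A {\em $k$-tape machine} is a Turing machine with $k$ read-write tapes, the first of which holds the input. The classes $\DTIME$ and $\NTIME$ allow any fixed number of tapes and ignore constant factors. A {\em $\Sigma_2$-machine} is an alternating multitape machine that makes existential moves followed by universal moves.

Fix a deterministic $k$-tape machine $M$. We cut each tape at its head and view it as two stacks, each with infinitely many blanks at the bottom. This gives $s=2k$ stacks. A step reads only the top symbols and changes the height of each stack by at most one. After halting, the machine idles.

Divide the first $Nb$ steps into $N$ {\em phases} of $b$ steps. At the start of a phase, each stack consists of a {\em window} on top, with at least $2b$ and fewer than $3b$ symbols, followed by {\em chunks} of exactly $b$ symbols. Initially the windows have $2b$ symbols. The $b$ steps of a phase stay within the windows. At the end of the phase we restore the size of each window. If it has fewer than $2b$ symbols, it {\em fetches} the top chunk. If it has at least $3b$ symbols, it {\em stores} its lowest $b$ symbols as a new top chunk. The {\em record} of the phase consists of the resulting state, the resulting windows, and the chunks that it stored. A record has $O(b)$ bits.

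A {\em pattern} $\tau$ specifies, for each phase and each stack, one of the three options fetch, store, or neither. In a pattern, each fetch is matched with the latest earlier store on the same stack that is still unmatched. If there is none, it receives the next initial chunk of that stack. Let $G_\tau$ be the graph on the phases $1,\ldots,N$ with the edges $(i,i+1)$, and with an edge $(j,i)$ whenever a store in phase $j$ is matched with a fetch in phase $i$. The edges coming from one stack do not conflict with each other, and the edges $(i,i+1)$ conflict with nothing. Thus $G_\tau$ is an $s$-page graph with in-degrees at most $s+1$.

A {\em certificate} consists of a pattern $\tau$, a set $F$ of edges of $G_\tau$, and a proposed record $y_j$ for every tail $j$ of an edge of $F$. Given the input and a certificate, we define records $r_1,\ldots,r_N$ in order. To obtain $r_i$ we carry out phase $i$. The data that it needs along an edge $(j,i)$ are read from $y_j$ if $(j,i)\in F$, and from $r_j$ otherwise. The initial windows and chunks are read from the input. Phase $i$ {\em fails} if these data are malformed, or if the sizes of the windows call for fetches and stores other than those in $\tau$. In that case $r_i$ is an error symbol.

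The {\em test} of phase $i$ checks that the phase does not fail, that $r_i=y_i$ if $y_i$ is part of the certificate, and, for $i=N$, that the state is accepting. The {\em cone} of $i$ consists of $i$ and its predecessors in $G_\tau-F$.

\begin{lemma}\label{lem:cert}
(1) If some certificate passes all tests, then $M$ accepts within $Nb$ steps.\\
(2) If $M$ accepts within $Nb$ steps, then the true pattern $\tau$, any set $F$ of edges of $G_\tau$, and the true records pass all tests.\\
(3) Given $\tau$ and $F$, the test of a phase whose cone has size $C$ can be performed by carrying out only the phases of the cone. It uses $O(C)$ proposed records and $O(C)$ initial windows and chunks.
\end{lemma}
\begin{proof}
For (1), we show by induction on $i$ that the first $i$ phases of the true computation follow $\tau$ and have the records $r_1,\ldots,r_i$. The earlier tests ensure that each $y_j$ used in phase $i$ is equal to $r_j$. So the phase starts with the true state and windows, and the chunks that $\tau$ assigns to it are the true top chunks. Since it does not fail, it follows $\tau$ and produces the true record. The last test then shows that $M$ accepts. Parts (2) and (3) follow from the definitions and the bound on the in-degrees.
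\end{proof}

\begin{theorem}\label{thm:speed}
For every deterministic $k$-tape machine $M$ there is a $\Sigma_2$-machine with the following property. Given an input $x$ and a binary number $t\ge16$ such that $M$ halts on $x$ within $t$ steps, it decides whether $M$ accepts $x$ in time
\[
O\bigl(|x|+t/(\log\log t)^{1/(6k)}\bigr).
\]
\end{theorem}
\begin{proof}
We may assume that $t$ is a large power of two. Let $N=\Theta(t^\delta)$ be a power of two, where $\delta>0$ is a small constant specified below, and let $b=t/N$. Put $h=(\log\log t)^{1/(6k)}$. By Corollary \ref{cor:seg}, every graph $G_\tau$ has a set $F$ of $O(N/h)$ edges for which all cones have size at most $N^{1/4}$.

The machine guesses a certificate with $O(N/h)$ edges in $F$. This takes $O(N+(b+\log N)N/h)=O(t/h)$ steps. It then chooses a phase $i$ universally and computes the cone of $i$. It rejects if the certificate is malformed or the cone has more than $N^{1/4}$ phases. Otherwise it performs the test of phase $i$ and accepts if the test is passed. By Lemma \ref{lem:cert}, the machine decides correctly.

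We account for the time of the test. All work on $\tau$, on $F$, and on the indices of records and chunks takes $N^{O(1)}$ steps in total. We choose $\delta$ so that this is $O(\sqrt t)$. In one pass over the certificate and one pass over $x$, the machine copies the $O(N^{1/4})$ required records, windows and chunks to a separate table; blank chunks are written directly. This takes $O(|x|+t/h)$ steps. It then carries out the phases of the cone in increasing order, appending each record to the table. The table always has $O(N^{1/4}b)$ symbols, and each phase requires a constant number of passes over it. These passes take $O(N^{1/2}b)=O(t/\sqrt N)$ steps in total.
\end{proof}

For the separation we use the tape reduction theorem of Book, Greibach and Wegbreit \cite{BGW}: a language accepted by a nondeterministic multitape machine in time $T(n)\ge n$ is accepted by a nondeterministic three-tape machine in time $O(T(n))$. At the cost of another constant factor we may fix the tape alphabet to consist of $0$, $1$, $\#$ and the blank. Let $\langle P\rangle$ denote a binary encoding of the transition table of such a three-tape machine $P$, and define
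\[
U=\bigl\{\,\langle P\rangle\#z\#1^T:\ P \text{ accepts } z \text{ within } T/|\langle P\rangle| \text{ steps}\,\bigr\}.
\]
One step of $P$ can be simulated in $O(|\langle P\rangle|)$ steps, so $U\in\NTIME(n)$.

\begin{theorem}\label{thm:sep}
For every $k\ge1$, no deterministic $k$-tape machine decides $U$ in time $O(n(\log\log n)^{1/(25k)})$. Consequently, $\NTIME(n)\not\subseteq\DTIME(nf(n))$ for every function $f(n)=(\log\log n)^{o(1)}$.
\end{theorem}
\begin{proof}
Let $g(n)=(\log\log n)^{1/(25k)}$, and suppose that a $k$-tape machine $M$ decides $U$ in time $O(ng(n))$. Let $L$ consist of the strings $z$ of the form $\langle P\rangle\#x$ such that $P$ does not accept $z$ within $|z|^2/|\langle P\rangle|$ steps.

On an input $z$ of length $n$, a machine with $k+1$ tapes can write $\langle P\rangle\#z\#1^{n^2}$ in time $O(n^2)$, run $M$ on this string, and reverse the answer. So it decides $L$ in time $O(n^2g(n))$. Put $h(n)=(\log\log n)^{1/(6k+6)}$. By Theorem \ref{thm:speed}, a $\Sigma_2$-machine decides $L$ within an easily computed time bound
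\[
S(n)=\Theta\bigl(n^2g(n)/h(n)\bigr).
\]

Once the existential choices $y$ of this machine are fixed, the statement that some universal branch rejects can be checked in nondeterministic time $O(S(n))$. By tape reduction, this statement is equivalent to the membership in $U$ of a string that can be written down from $z$ and $y$ in time $O(S(n))$. The machine $M$ decides this membership in time $O(S(n)g(n))$. Guessing $y$ and running $M$, we therefore accept $L$ in nondeterministic time
\[
O\bigl(n^2g(n)^2/h(n)\bigr)=o(n^2),
\]
where we used $2/(25k)<1/(6k+6)$.

By tape reduction again, some three-tape machine $P$ accepts $L$ in time $o(n^2)$. Take $z=\langle P\rangle\#x$ with $x$ sufficiently long. Then $P$ accepts $z$ if and only if it does so within $|z|^2/|\langle P\rangle|$ steps, that is, if and only if $z\notin L$. This is a contradiction.
\end{proof}

For a linear-time machine we can take both $b$ and $q$ to be constants. Here we use the full strength of Theorem \ref{thm:depth}, namely that the depth is independent of the size of the graph.

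\begin{theorem}\label{thm:cnf}
Let $M$ be a deterministic multitape machine that runs in linear time on binary inputs. For every $\varepsilon>0$ there is a constant $W$ such that, for all large $n$, the set of accepted inputs of length $n$ is defined by a disjunction of at most $2^{\varepsilon n}$ CNF formulas whose clauses have at most $W$ literals.
\end{theorem}
\begin{proof}
Let the running time be at most $cn$, and put $N=\lceil cn/b\rceil$. Choose the constant $b$ so large that the number $3^{sN}$ of patterns is at most $2^{\varepsilon n/2}$ for large $n$. For every pattern $\tau$, fix a set $F$ as in Theorem \ref{thm:depth}. The proposed records have $O(bN/q)$ bits in total, which is at most $\varepsilon n/2$ if the constant $q$ is large enough. This leaves at most $2^{\varepsilon n}$ certificates, and by Lemma \ref{lem:cert} an input is accepted if and only if one of them passes all tests.

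The cones have bounded size. So for a fixed certificate, each test depends on at most $W$ input bits, for some constant $W$. The conjunction of the tests is therefore a CNF formula of width $W$.
\end{proof}

\section{The Hard Graph}

We show finally that no segregator theorem can go beyond $\log\log n$. The construction uses the monotone expanders of Bourgain and Yehudayoff \cite{BY}: there are constants $d$ and $c>0$ such that, for every $m$, there are $d$ strictly increasing partial functions from $\{1,\ldots,m\}$ to itself under which every set $S$ with $|S|\le m/2$ has at least $(1+c)|S|$ images in total. (Bounded values of $m$ are covered by increasing $d$.)

We will work with intervals of various sizes, called {\em buffers}. For a subset $S$ of a buffer $B$, let $\mu(S)=|S|/|B|$.

\begin{lemma}\label{lem:link}
There is a constant $d_0$ with the following property. Let $B$ be a buffer to the left of a buffer $B'$, with $|B|/|B'|\in\{\frac12,1,2\}$. They can be joined by $d_0$ matchings, each without conflicts, so that the set $\Gamma(S)\subseteq B$ of neighbors of any $S\subseteq B'$ satisfies
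\[
\mu(\Gamma(S))\ge\min\{4\mu(S),1/2\}.
\]
\end{lemma}
\begin{proof}
Number $B$ from left to right and $B'$ from right to left. A strictly increasing partial function from $B'$ to $B$ then gives a matching of nested edges.

First map $B'$ to $B$ without decreasing $\mu$. If the sizes are equal, use the identity. If $B$ is larger, use the two functions $j\mapsto 2j-1$ and $j\mapsto 2j$. If $B$ is smaller, use the restrictions of $j\mapsto\lceil j/2\rceil$ to the odd and to the even numbers. Now add the identity to the expander on $B$, and follow the first map by all compositions of a fixed number of its functions. Each round multiplies the size of the image by at least $1+c$, until it exceeds $|B|/2$. So a constant number of rounds suffices. All the compositions are strictly increasing.
\end{proof}

We call this set of edges a {\em link} $B\to B'$. Let $h\ge1$ and $m=2^{2^{h-1}}$, and take a complete binary tree of height $h$. A vertex $v$ at level $j$ of the tree, where the root has level $0$, receives three buffers $B^0_v,B^1_v,B^2_v$ of size $m/2^j$. We lay them out recursively in the order
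\[
B^0_v,\quad\text{left subtree of }v,\quad B^1_v,\quad\text{right subtree of }v,\quad B^2_v .
\]
The {\em links of $v$} are $B^0_v\to B^1_v$ and $B^1_v\to B^2_v$ and, if $v$ has a left child $u$ and a right child $u'$, also
\[
B^0_v\to B^0_u,\qquad B^2_u\to B^1_v,\qquad B^1_v\to B^0_{u'},\qquad B^2_{u'}\to B^2_v .
\]
Let $H$ be the resulting graph. It has $n=3(h+1)m$ nodes, so $m=\Theta(n/\log\log n)$.

The links of one vertex fit in $6d_0$ pages. Two vertices whose levels have the same parity can use the same pages. Indeed, either their subtrees occupy disjoint intervals, or one is at least two levels below the other. In the second case, the interval occupied by the lower subtree contains no endpoint of a link of the upper vertex. Hence $H$ has $12d_0$ pages, each of which is a matching.

\begin{lemma}\label{lem:robust}
If $J$ is a set of at most $m/64$ nodes, then some node of $H-J$ has more than $m/16$ predecessors in $H-J$, and $H-J$ has depth at least $2^{h-1}$.
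\end{lemma}
\begin{proof}
Call a vertex of the tree {\em bad} if $J$ contains more than a $1/32$ fraction of one of its buffers. A bad vertex at level $j$ accounts for more than $m/(32\cdot2^j)$ nodes of $J$, and its subtree has $2^{h-j}$ leaves. So the subtrees of the bad vertices contain at most $32\cdot 2^h|J|/m\le2^{h-1}$ leaves. Remove these subtrees. What remains is a tree that contains the root and at least $2^{h-1}$ of the original leaves.

List the buffers of the remaining vertices from left to right as $B_1,\ldots,B_r$. Then $r\ge3\cdot2^{h-1}$, and $|B_1|=|B_r|=m$. There is a link $B_i\to B_{i+1}$ for every $i<r$, since a removed subtree is bypassed by a link between two buffers of its parent. For $S\subseteq B_{i+1}$, let $\Gamma(S)\subseteq B_i$ refer to this link.

\begin{claim}
There are sets $X_i$ with $J\cap B_i\subseteq X_i\subseteq B_i$ and $\mu(X_i)\le1/16$, such that every $S\subseteq B_{i+1}\setminus X_{i+1}$ with $\mu(S)\le1/16$ satisfies $\mu(\Gamma(S)\setminus X_i)\ge2\mu(S)$.
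\end{claim}
\begin{proof}
Let $X_1=J\cap B_1$. Given $X_i$, choose a maximal set $Y\subseteq B_{i+1}$ subject to
\[
\mu(Y)\le1/8\qquad\text{and}\qquad\mu(\Gamma(Y)\setminus X_i)\le2\mu(Y).
\]
The empty set satisfies these conditions. By Lemma \ref{lem:link}, $4\mu(Y)\le\mu(\Gamma(Y))\le2\mu(Y)+1/16$, so $\mu(Y)\le1/32$. Put $X_{i+1}=Y\cup(J\cap B_{i+1})$; then $\mu(X_{i+1})\le1/16$. If some set $S$ violated the claim, then $Y\cup S$ would satisfy both conditions, contrary to the maximality of $Y$.
\end{proof}

Let $S_r$ consist of a single node of $B_r\setminus X_r$, and define $S_i=\Gamma(S_{i+1})\setminus X_i$ for $i=r-1,\ldots,1$. Every node of $S_i$ has a path to $S_r$ that avoids $J$. We start with $\mu(S_r)=1/m$, and by the claim $\mu$ at least doubles in each step as long as it is at most $1/16$. If $\mu(S_{i+1})>1/16$, then Lemma \ref{lem:link} gives $\mu(S_i)\ge1/4-1/16>1/16$. Since $r-1\ge2^{h-1}=\log m$, we conclude that $\mu(S_1)>1/16$. Both statements of the lemma follow.
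\end{proof}

Deleting an endpoint of an edge also deletes the edge. So the second statement of the lemma shows that the depth in Theorem \ref{thm:depth} must in general be at least exponential in $q$, even for bounded degree. The first statement gives the lower bound for segregators.

\begin{theorem}\label{thm:lower}
There are constants $k$ and $c>0$ such that, for infinitely many $n$, there is a $k$-page graph with $n$ nodes and maximum degree at most $k$ in which, after the deletion of any $cn/\log\log n$ nodes, some node still has at least $cn/\log\log n$ predecessors.
\end{theorem}

\begin{thebibliography}{99}
\small

\bibitem{B+} M.~A. Bekos, M.~Kaufmann, F.~Klute, S.~Pupyrev, C.~Raftopoulou, T.~Ueckerdt. Four pages are indeed necessary for planar graphs. {\em J. Comput. Geom.} 11, 2020.

\bibitem{BK} F.~Bernhart, P.~C. Kainen. The book thickness of a graph. {\em J. Combin. Theory Ser. B} 27, 1979.

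\bibitem{BGW} R.~V. Book, S.~A. Greibach, B.~Wegbreit. Time- and tape-bounded Turing acceptors and AFLs. {\em J. Comput. System Sci.} 4, 1970.

\bibitem{BY} J.~Bourgain, A.~Yehudayoff. Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders. {\em Geom. Funct. Anal.} 23, 2013.

\bibitem{Ca} C.~Calabro. A lower bound on the size of series-parallel graphs dense in long paths. ECCC Report TR08-110, 2008.

\bibitem{Da} J.~Davies. Improved bounds for colouring circle graphs. {\em Proc. Amer. Math. Soc.} 150, 2022.

\bibitem{DM} J.~Davies, R.~McCarty. Circle graphs are quadratically $\chi$-bounded. {\em Bull. Lond. Math. Soc.} 53, 2021.

\bibitem{DSW} V.~Dujmovi\'c, A.~Sidiropoulos, D.~R. Wood. Layouts of expander graphs. {\em Chicago J. Theoret. Comput. Sci.}, 2016.

\bibitem{DS} Z.~Dvo\v{r}\'ak, J.-S. Sereni. On fractional fragility rates of graph classes. {\em Electron. J. Combin.} 27(4), 2020.

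\bibitem{DT} P.~W. Dymond, M.~Tompa. Speedups of deterministic machines by synchronous parallel machines. {\em J. Comput. System Sci.} 30, 1985.

\bibitem{GKS} Z.~Galil, R.~Kannan, E.~Szemer\'edi. On nontrivial separators for $k$-page graphs and simulations by nondeterministic one-tape Turing machines. {\em J. Comput. System Sci.} 38, 1989.

\bibitem{Gu} S.~Gupta. Alternating time versus deterministic time: a separation. {\em Math. Systems Theory} 29, 1996.

\bibitem{HPV} J.~Hopcroft, W.~Paul, L.~Valiant. On time versus space. {\em J. ACM} 24, 1977.

\bibitem{PPST} W.~J. Paul, N.~Pippenger, E.~Szemer\'edi, W.~T. Trotter. On determinism versus non-determinism and related problems. {\em Proc. 24th FOCS}, 1983.

\bibitem{Sa} R.~Santhanam. On separators, segregators and time versus space. {\em Proc. 16th IEEE Conference on Computational Complexity}, 2001.

\bibitem{Sc} G.~Schnitger. On depth-reduction and grates. {\em Proc. 24th FOCS}, 1983.

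\bibitem{Va} L.~G. Valiant. Graph-theoretic arguments in low-level complexity. {\em Proc. 6th MFCS}, 1977.

\bibitem{Wi} R.~R. Williams. Simulating time with square-root space. {\em Proc. 57th STOC}, 2025.

\bibitem{Ya1} M.~Yannakakis. Embedding planar graphs in four pages. {\em J. Comput. System Sci.} 38, 1989.

\bibitem{Ya2} M.~Yannakakis. Planar graphs that need four pages. {\em J. Combin. Theory Ser. B} 145, 2020.

\end{thebibliography}

\end{document}
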